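\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bd}{\int_{\partial\Omega}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Robin negative parameter and prescribed volume]{A sharp estimate for the first Robin-Laplacian eigenvalue with negative boundary parameter and prescribed volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every negative boundary parameter, the disc is the only maximizer of the first Robin eigenvalue among simply connected planar Lipschitz domains of given area. For $n\ge3$ we prove the corresponding inequality for convex sets of given volume, when the parameter lies below a threshold depending only on $n$ and on the volume. In the plane, the test function depends on a weighted distance to the boundary, and the weight is a function of the geodesic distance from a suitable centre.
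\end{abstract}
\maketitle

\section{Introduction}

Given a bounded Lipschitz domain $\Omega\subset\R^n$ with outer normal $\nu$ and a number $\alpha<0$, consider the problem
\[
-\Delta u=\lambda u\ \text{ in }\Omega,\qquad \frac{\partial u}{\partial\nu}+\alpha u=0\ \text{ on }\partial\Omega .
\]
Its lowest eigenvalue is
\[
\lambda(\alpha,\Omega)=\min_{v\in H^1(\Omega)\setminus\{0\}}\frac{\int_\Omega|\nabla v|^2\,dx+\alpha\bd v^2\,d\mathcal H^{n-1}}{\int_\Omega v^2\,dx}.
\]
Let $\Omega^\sharp$ be a ball with the same \emph{volume} as $\Omega$, and let $R$ be its radius. We study the inequality
\begin{equation}\label{goal}
\lambda(\alpha,\Omega)\le\lambda(\alpha,\Omega^\sharp).
\end{equation}
We prove it, with equality only for balls, in two cases:
\begin{itemize}
\item $n=2$, $\Omega$ simply connected, and every $\alpha<0$ (Theorem \ref{plane});
\item $n\ge3$, $\Omega$ convex, and $|\alpha|R$ larger than a dimensional constant (Theorem \ref{space}).
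\end{itemize}

Bareket \cite{Ba} conjectured \eqref{goal} in the plane in 1977. The ball is a local maximizer \cite{FNT}, but Freitas and Krej\v ci\v r\'ik \cite{FK} found that spherical shells violate \eqref{goal} for large $|\alpha|$. They also proved \eqref{goal} in the plane for small $|\alpha|$. Antunes, Freitas and Krej\v ci\v r\'ik \cite{AFK} then conjectured that \eqref{goal} holds for all $\alpha<0$ among simply connected planar domains, and among convex sets when $n\ge 3$. These are Open problems 3 and 2 of Bucur, Ferone, Nitsch and Trombetti \cite{BFNT}.

The closest results are recent. Dai, Sun and Zhang \cite{DSZ} showed, with the help of interval arithmetic, that \eqref{goal} holds for all planar Lipschitz domains exactly when $|\alpha|R\le4.1115\ldots$ To our knowledge, beyond this value \eqref{goal} was open even for convex planar sets. Gavitone, Krej\v ci\v r\'ik and Paoli \cite{GKP} proved \eqref{goal} for convex sets in any dimension when $|\alpha|R$ is small.

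With the \emph{perimeter} prescribed instead, the ball is known to be optimal for every $\alpha<0$. This was proved in the plane in \cite{AFK}, for convex sets in \cite{BFNT}, and for all Lipschitz sets by Zhao \cite{Z}. The eigenvalue of a ball increases with its radius \cite[Theorem 5]{AFK}, so by the isoperimetric inequality \eqref{goal} is the stronger statement whenever it holds.

As in \cite{AFK,BFNT,FK}, our starting point is the method of parallel coordinates of Payne and Weinberger \cite{PW}. It gives test functions that are constant on $\partial\Omega$. For large $|\alpha|$ these cannot prove \eqref{goal}, because the eigenfunction concentrates where the boundary is most curved. In the plane we therefore let the parallel curves start at different times from different boundary points. The Gauss--Bonnet formula then reduces the energy to an integral over $\partial\Omega$. We choose the starting time as a function of the geodesic distance from the centre of a geodesic version of Bonnesen's minimal annulus \cite{Bo,Fu}. This distance oscillates at least twice along $\partial\Omega$, and the oscillation provides the gain we need. The proof does not use \cite{DSZ}, and its numerical inequalities can be checked by hand.

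Theorem \ref{plane} settles the planar conjecture. For $n\ge3$ a bounded range of parameters remains open, as discussed in the last section.

\section{Notation and preliminaries}

We write $|\cdot|$ for volume, $P$ for perimeter, $B$ for the unit ball and $\omega_n=|B|$. The distance to $\partial\Omega$ is $d$, the inradius is $r_\Omega$, and measures are omitted from integrals when they are clear. Since $\lambda(\alpha,t\Omega)=t^{-2}\lambda(t\alpha,\Omega)$, we normalize $|\Omega|=\omega_n$. Set $\beta=-\alpha$ and $\lambda(\alpha,B)=-k^2$. Let $\phi$ be the regular radial solution of $\Delta\phi=k^2\phi$ with $\phi(1)=1$, so that $\phi'(1)=\beta$. Define
\[
Q(\psi)=\int_\Omega\big(|\nabla\psi|^2+k^2\psi^2\big)-\beta\bd\psi^2 .
\]
Then $\lambda(\alpha,\Omega)\le\lambda(\alpha,B)+Q(\psi)/\int_\Omega\psi^2$, and our task is to make $Q$ negative.

\medskip\noindent{\bf The planar profile.}
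For $n=2$ we have $\phi(t)=I_0(kt)/I_0(k)$. Let $\Phi=\phi$ on $[0,1]$ and $\Phi(t)=\exp(\beta(t-1))$ for $t\ge1$. Put
\[
e=\Phi'^2+k^2\Phi^2,\qquad E(t)=\int_0^t(t-t')e(t')\,dt'\quad(t\ge0),\qquad E(t)=0\quad(t\le0).
\]
The function $E$ is convex. Finally set
\[
A=E(1),\qquad\sigma=\frac A{e(0)},\qquad\ell=\max\Big\{\frac1{2\beta},\frac A{\beta+A}\Big\},\qquad D=E'-\beta\Phi^2-E .
\]

\begin{lemma}\label{bessel}
\begin{enumerate}
\item[(i)] $E'(1)=\beta+A=k^2-\beta^2$, and $0<A<0.7$.
\item[(ii)] If $k^2\le5$, then $\sigma<1$. If $k^2\le15/2$, then $\sigma\le0.95+k^2/16$. If $\sigma\ge1$, then $E(t)\le\frac12At^2(1+t^2)$ on $[0,1]$.
\item[(iii)] On $[1,\infty)$ we have $E\le\ell E'$ and $D\le0.03\,\big(E-A-A\log(E/A)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Differentiation shows that $E'=t(k^2\phi^2-\phi'^2)$ and $E=tE'-t\phi\phi'$ on $[0,1]$. This gives the identities. Write $I_0(x)^2=\sum_{j\ge0}a_jx^{2j}$, where $a_j=(2j)!/(4^jj!^4)$. Since $(E/t)'=\phi\phi'/t$,
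\begin{equation}\label{series}
E(t)=\frac1{I_0(k)^2}\sum_{j\ge1}\frac{j\,a_j}{2j-1}(kt)^{2j}\qquad(0\le t\le1).
\end{equation}
With $y=k^2$ we obtain
\[
(0.7-A)I_0(k)^2\ge0.7-0.15\,y+\frac{y^2}{320}+\frac{y^3}{1152}.
\]
The right side is positive, as one sees by replacing $y^2$ and $y^3$ with their tangents at $y=13/2$.

(ii) By \eqref{series}, $\sigma=\sum_{j\ge1}\frac{ja_j}{2j-1}y^{j-1}$. The ratio of consecutive terms is $\frac{(2j-1)y}{2j(j+1)^2}$, so for $y\le15/2$
\[
\sigma\le\frac12+\frac y{16}+\frac{y^2}{192}+\frac{5y^3}{18432\,(1-7y/200)} .
\]
At $y=5$ the right side is less than $0.99$. At $y=15/2$ its last two terms add up to less than $0.45$. The last claim follows from $E(t)/A\le t^2\big(\frac1{2\sigma}+(1-\frac1{2\sigma})t^2\big)$, which is again a consequence of \eqref{series}.

(iii) Let $\eta=2\beta A-\beta-A$. On $[1,\infty)$ we have
\[
E''=2\beta E'-\eta,\qquad D''=\frac{\eta}{\beta^2+k^2}E'',\qquad D(1)=D'(1)=0 .
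\]
The function $\ell E'-E$ is nonnegative at $1$ and has derivative $(2\beta\ell-1)E'-\ell\eta$. If $\eta\le0$, then $2\beta\ell=1$ and $D\le0$, so both claims hold.

If $\eta>0$, then $2\beta\ell-1=\eta/(\beta+A)$. The derivative above is therefore at least $\eta(1-\ell)>0$, and $E\le\ell E'$. Moreover $E'-E'(1)\le2\beta(E-A)$, whence
\[
\frac{D'}{E'}=\frac{\eta}{\beta^2+k^2}\,\frac{E'-E'(1)}{E'}\le\frac{2\beta\ell\eta}{\beta^2+k^2}\Big(1-\frac AE\Big).
\]
By (i) the constant is at most $\frac{0.7(0.4\beta-0.7)}{(\beta+0.7)(\beta+0.5)}$. This is less than $0.03$, because $0.03\beta^2-0.244\beta+0.5005$ has negative discriminant. Multiply by $E'$ and integrate.
\end{proof}

H\"older's inequality $(\int u)^3\le(\int\sqrt u)^2\int u^2$, applied with the semicircle weight, gives for $m\ge h>0$
\begin{equation}\label{semi}
\int_{m-h}^{m+h}\sqrt{u\,\big(h^2-(u-m)^2\big)}\,du\ge\frac{\pi h^2}2\,\frac{m^{3/2}}{\sqrt{m^2+h^2/4}} .
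\end{equation}

\medskip\noindent{\bf Geodesic distance.}
Let $\Omega\subset\R^2$ be smooth and simply connected, with area $\pi$. Denote by $s$ the counterclockwise arclength on $\partial\Omega$, by $\kappa$ the curvature, and by $\dist_\Omega$ the length metric of $\overline\Omega$.

We use two known facts. The space $(\overline\Omega,\dist_\Omega)$ is CAT(0) \cite{Bi}. Its shortest paths are $C^{1,1}$, with curvature at most $\max|\kappa|$ \cite{ABB}. In particular, shortest paths are unique and depend continuously, in $C^1$, on their distinct endpoints.

Fix $o\in\Omega$ and let $r=\dist_\Omega(o,\cdot)$. The CAT(0) inequality gives $D^2(r^2/2)\ge I$. Also, $r$ is locally semiconcave in $\Omega\setminus\{o\}$, since a shortest path to an interior point ends with a segment. Hence $r\in C^{1,1}_{\rm loc}(\Omega\setminus\{o\})$, with
\[
|\nabla r|=1,\qquad\Delta r\ge1/r .
\]
The vector $\nabla r$ is the final direction of the shortest path. It is thus continuous up to $\partial\Omega$, where $\nabla r\cdot\nu\ge0$. Define on $\partial\Omega$ the angle $\vartheta\in[-\frac\pi2,\frac\pi2]$ by $\cos\vartheta=\nabla r\cdot\nu$ and $\sin\vartheta=dr/ds$. Set
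\[
a=\min_{\partial\Omega}r,\qquad b=\max_{\partial\Omega}r=\max_{\overline\Omega}r,\qquad X=b-a,\qquad g(\vartheta)=\cos\vartheta+\vartheta\sin\vartheta .
\]
The set $\{r<a\}$ is a Euclidean disc, and $a\le r_\Omega\le1\le b$.

For Lipschitz $G$ and for $\rho\in C^1$ we have
\begin{align}
\bd G(r)\cos\vartheta&=2\pi aG(a)+\int_{\{r>a\}}\big(G'(r)+G(r)\Delta r\big),\label{div}\\
\bd\rho(r)\kappa&=2\pi\rho(a)+\int_{\{r>a\}}\rho'(r)\Delta r+\bd\rho'(r)\,\vartheta\sin\vartheta .\label{curv}
\end{align}
The first formula is the divergence theorem. For the second, let $\theta$ be the argument of $\nabla r$. Then $\kappa\,ds=d\theta-d\vartheta$ on the boundary and $dr\wedge d\theta=\Delta r\,dx$ inside, so \eqref{curv} follows from Stokes' formula and an integration by parts. To be precise, one argues on $\{d>\varepsilon\}$ and lets $\varepsilon\to0$. Taking $G=\rho'$ with $\rho\in C^{1,1}([0,b])$, we can eliminate $\Delta r$:
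\begin{equation}\label{mink}
\bd\rho(r)\kappa=2\pi\rho(0)+\bd\rho'(r)g(\vartheta)-\int_\Omega\rho''(r).
\end{equation}

The next lemma adapts Bonnesen's argument \cite{Bo,Fu} to the geodesic distance.

\begin{lemma}\label{centre}
The point $o$ can be chosen so that
\begin{equation}\label{four}
\bd p(r)|\sin\vartheta|\ge4\int_a^bp\qquad\text{for every continuous }p\ge0 .
\end{equation}
For this choice,
\begin{equation}\label{bonn}
\bd\cos\vartheta\ge2\pi\frac{1+ab}{a+b},\qquad P(\Omega)\ge\pi\sqrt{4+X^2}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $o\in\overline\Omega$ minimizing $X$. Moving a boundary point slightly along the inner normal does not increase $X$, so we may take $o\in\Omega$. If $X=0$, then $\Omega$ is a disc and everything is clear.

Let $X>0$. We claim that there are four boundary points, in cyclic order, at which $r$ equals $a,b,a,b$. This implies \eqref{four}.

If the claim fails, all farthest points lie in one open arc of $\partial\Omega\setminus\{r=a\}$. Join $o$ to the ends of this arc by segments. Shortest paths from $o$ to the arc do not cross these segments, by uniqueness. They do not start along them either, since the segments meet $\partial\Omega$ orthogonally. Let $\mathcal F$ and $\mathcal N$ be the compact sets of initial directions of the shortest paths to farthest and to nearest points. They lie in disjoint arcs of the unit circle, so for some vector $v$
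\[
\min_{\omega\in\mathcal F}v\cdot\omega>\max_{\omega\in\mathcal N}v\cdot\omega .
\]
When $o$ is replaced by $o+\varepsilon v$, the change in $X$ is at most $\varepsilon(\max_{\mathcal N}v\cdot\omega-\min_{\mathcal F}v\cdot\omega)+o(\varepsilon)$. This contradicts minimality.

Now take $G(r)=(r+ab/r)/(a+b)$. It satisfies $0<G\le1$ on $[a,b]$, $G(a)=1$ and $G'+G/r=2/(a+b)$. By \eqref{div}, $\bd G\cos\vartheta\ge2\pi(1+ab)/(a+b)$, which gives the first inequality in \eqref{bonn}. Next use $1\ge G\cos\vartheta+\sqrt{1-G^2}\,|\sin\vartheta|$ and $\int_a^b\sqrt{1-G^2}=\frac{\pi X^2}{4(a+b)}$. With \eqref{four} they yield
\[
P(\Omega)\ge\pi\,\frac{2+2ab+X^2}{a+b}=\frac\pi2\Big(\frac{4+X^2}{a+b}+a+b\Big)\ge\pi\sqrt{4+X^2}.\qedhere
\]
\end{proof}

\medskip\noindent{\bf Convex bodies.}
We refer to \cite{S} for the following facts. Let $N=n-1$. For a convex body $K$, let $h_K$ be its support function and $S_i(K)$, $0\le i\le N$, its area measures. Define the normalized mixed volumes
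\[
V_i(K)=V(K[i],B[n-i])/\omega_n .
\]
Thus $V_0=1$, $|K|=\omega_nV_n$ and $P(K)=n\omega_nV_{n-1}$. By the Aleksandrov--Fenchel inequality, $\log V_i$ is concave in $i$. If $K$ is of class $C^\infty_+$ and $0\le i\le n-2$, then
\begin{equation}\label{mixed}
V(f_1,f_2,K[i],B[n-2-i])=\frac1n\int_{\mathbb S^{n-1}}\big(f_1f_2\tr T_i-T_i\nabla f_1\cdot\nabla f_2\big).
\end{equation}
Here $T_i$ is a nonnegative symmetric tensor, $\tr T_i$ is the density of $S_i(K)$, and $T_0=I/N$.

Let $K_t$ be the inner parallel sets of $K$. The function $P(K_t)^{1/N}$ is concave, and $-\frac d{dt}P(K_t)\ge nN\omega_nV_{n-2}(K_t)$ for a.e.\ $t$ \cite[Section 3]{BFNT}. Hence, with $R_K=V_{n-1}(K)/V_{n-2}(K)$, the inradius of $K$ is at most $R_K$ and $P(K_t)\le P(K)(1-t/R_K)^N$. Put $p=\phi'/\phi$. The coarea formula shows that $\psi=\phi(R_K-\dist(\cdot,\partial K))/\phi(R_K)$ satisfies
\begin{equation}\label{web}
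\int_K\big(|\nabla\psi|^2+k^2\psi^2\big)\le p(R_K)\,P(K).
\end{equation}
Finally, the asymptotic expansion of the Bessel functions gives, as $\beta\to\infty$ and uniformly for $r\in[\frac12,2]$,
\begin{equation}\label{asym}
p(r)=\beta+O(1),\qquad p'(r)=\frac N{2r^2}+o(1),\qquad\mu:=k^2-\beta^2=N\beta+O(1).
\end{equation}

\section{Main results}

In the next two lemmas $\Omega\subset\R^2$ is smooth and simply connected, with area $\pi$. Let $f\ge1$ be a function on $\partial\Omega$ whose Lipschitz constant with respect to $\dist_\Omega$ is less than $1$. Define
\[
\xi(x)=\max_{x'\in\partial\Omega}\big(f(x')-\dist_\Omega(x,x')\big),\qquad\psi_f=\Phi(\xi).
\]
Then $\xi=f$ on $\partial\Omega$, $|\nabla\xi|\le1$ and $\xi\ge1-d\ge0$. Define also
\[
\gamma=\arcsin\frac{df}{ds},\qquad t_0=\frac1{2\pi}\bd\big(f\kappa-g(\gamma)\big).
\]
The first lemma is a weighted form of Sz.-Nagy's estimate \cite{SN} for the length of inner parallel curves.

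\begin{lemma}\label{nagy}
We have $t_0\le m:=\min\xi$, and
\[
Q(\psi_f)\le\bd\big(E'(f)g(\gamma)-\beta\Phi(f)^2-E(f)\kappa\big)+2\pi E(t_0).
\]
\end{lemma}

\begin{proof}
Mollifying $f$ along $\partial\Omega$ changes its Lipschitz constant by $o(1)$. The quantities $m$, $t_0$, $\int_\Omega e(\xi)$ and the boundary integral all converge, and $Q(\psi_f)\le\int_\Omega e(\xi)-\beta\bd\Phi(f)^2$. So it suffices to bound $t_0$ and $\int_\Omega e(\xi)$ for smooth $f$.

Let $x\in\Omega$ and let $x'$ be a maximizer in the definition of $\xi(x)$. Since the Lipschitz constant is less than $1$, the shortest path from $x$ to $x'$ meets $\partial\Omega$ only at $x'$. It is therefore a segment, and $\xi$ increases along it with slope $1$. It follows that $|\nabla\xi|=1$ a.e.\ and that $\xi$ is locally semiconvex. Near $\partial\Omega$, $\xi$ is the smooth solution of the eikonal equation given by characteristics, and $\nabla\xi$ makes the angle $\gamma$ with $\nu$.

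By mollification we get $\xi_\varepsilon\in C^\infty(\overline\Omega)$, equal to $\xi$ near $\partial\Omega$, with $D^2\xi_\varepsilon\ge-CI$. These functions converge uniformly to $\xi$. Their first and second derivatives converge a.e.\ to those of $\xi$, the latter in the sense of Aleksandrov.

Let $U_\varepsilon$ be the set of noncritical points $x$ of $\xi_\varepsilon$ whose component in $\{\xi_\varepsilon\ge\xi_\varepsilon(x)\}$ meets $\partial\Omega$. Suppose that $\xi$ is differentiable at $x$. Then it is differentiable along the whole segment $[x,x']$, and by semiconvexity $\nabla\xi_\varepsilon\to\nabla\xi$ uniformly there. So $x\in U_\varepsilon$ for small $\varepsilon$, and $1_{U_\varepsilon}\to1$ a.e. Note also that $D^2\xi(\nabla\xi,\nabla\xi)=0$ a.e.

Let $t>\min\xi_\varepsilon$ be a regular value of $\xi_\varepsilon$ and of $f$. Remove from $\Omega$ the components of $\{\xi_\varepsilon\ge t\}$ that meet $\partial\Omega$. What remains is a nonempty union of topological discs. They are bounded by $U_\varepsilon\cap\{\xi_\varepsilon=t\}$ and $\partial\Omega\cap\{f<t\}$, with exterior angles $|\gamma|$ at the corners. If $\kappa_\varepsilon$ is the curvature of the level lines, the Gauss--Bonnet formula gives
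\begin{equation}\label{GB}
\int_{U_\varepsilon\cap\{\xi_\varepsilon=t\}}\kappa_\varepsilon\ge2\pi-\int_{\{f<t\}}\kappa-\sum_{f=t}|\gamma|=\int_{\{f>t\}}\kappa-\sum_{f=t}|\gamma| .
\end{equation}

Let $\chi_2\ge0$ be continuous on $[m,\infty)$ and zero on $(-\infty,m)$. Set $\chi_1(t)=\int_m^t\chi_2$ and $\chi_0(t)=\int_m^t\chi_1$. On $U_\varepsilon$ we have
\[
\Delta\xi_\varepsilon=\kappa_\varepsilon|\nabla\xi_\varepsilon|+\frac{D^2\xi_\varepsilon(\nabla\xi_\varepsilon,\nabla\xi_\varepsilon)}{|\nabla\xi_\varepsilon|^2},
\]
and elsewhere $\Delta\xi_\varepsilon\ge-2C$. The last term in the display is at least $-C$ and tends to $0$ a.e. By Fatou's lemma, the coarea formula and \eqref{GB},
\[
\liminf_{\varepsilon\to0}\int_\Omega\chi_1(\xi_\varepsilon)\Delta\xi_\varepsilon\ge\bd\big(\chi_0(f)\kappa-\chi_1(f)\gamma\sin\gamma\big).
\]
Since $\int_\Omega\chi_2(\xi_\varepsilon)|\nabla\xi_\varepsilon|^2=\bd\chi_1(f)\cos\gamma-\int_\Omega\chi_1(\xi_\varepsilon)\Delta\xi_\varepsilon$, we conclude that
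\begin{equation}\label{chi}
0\le\int_\Omega\chi_2(\xi)\le\bd\big(\chi_1(f)g(\gamma)-\chi_0(f)\kappa\big).
\end{equation}

First let $\chi_2$ have integral $1$ and concentrate at $m$. As $m<\min f$, \eqref{chi} gives $t_0\le m$. Next take $\chi_2=e$ on $[m,\infty)$. The right side of \eqref{chi} becomes
\[
\bd\big(E'(f)g(\gamma)-E(f)\kappa\big)+2\pi\big(E(m)+E'(m)(t_0-m)\big).
\]
By convexity, the last term is at most $2\pi E(t_0)$.
\end{proof}

From now on $o$ is the point given by Lemma \ref{centre}.

\begin{lemma}\label{key}
Let $\rho\in C^{1,1}([0,b])$ be nondecreasing on $[a,b]$, with $\rho(a)\ge A$. On $[a,b]$ define $\Xi\ge1$ by $E(\Xi)=\rho$, and put $\tau=\Xi'$. Then $0\le\tau\le\ell\rho'/\rho$. If $\max\tau<1$, the function $f=\Xi(r)$ is admissible and
\begin{equation}\label{basic}
\begin{split}
-Q(\psi_f)\ge{}&\bd\Big(\rho'-\rho-D(\Xi)+\frac{(1-\tau)\rho'}2\sin^2\vartheta\Big)\\
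&+2\pi\rho(0)-\int_\Omega\rho''(r)-2\pi E(t_0),
\end{split}
\end{equation}
where $\rho$, $\Xi$ and $\tau$ are evaluated at $r$. If moreover $\rho(a)=A$ and $\tau\le\tau_*\le\frac12$, then
\begin{equation}\label{t0}
t_0\le\tau_*(1-a)\Big(1+\frac{b-1}{a+b}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\rho'=\tau E'(\Xi)$, so the bound on $\tau$ follows from Lemma \ref{bessel}(iii). Also $\sin\gamma=\tau\sin\vartheta$. The function $g(\arcsin u)-1=\int_0^u\arcsin$ is a power series in $u^2$ with positive coefficients and first term $u^2/2$. Therefore
\[
\rho'\big(g(\vartheta)-1\big)-E'(\Xi)\big(g(\gamma)-1\big)\ge(1-\tau)\rho'\big(g(\vartheta)-1\big)\ge\tfrac12(1-\tau)\rho'\sin^2\vartheta .
\]
Inserting this and \eqref{mink} into Lemma \ref{nagy} gives \eqref{basic}.

For \eqref{t0}, apply \eqref{curv} to $\Xi$ and \eqref{div} to $G=1$. Using $\Delta r\ge0$, $g(\gamma)\ge1$ and $\vartheta\sin\vartheta\le2(1-\cos\vartheta)$, we find
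\[
2\pi t_0\le2\pi+\tau_*\Big(2P(\Omega)-\bd\cos\vartheta-2\pi a\Big)-P(\Omega).
\]
Since $P(\Omega)\ge2\pi$ and $\tau_*\le\frac12$, \eqref{bonn} gives $t_0\le\tau_*\big(2-a-\frac{1+ab}{a+b}\big)$. This is \eqref{t0}.
\end{proof}

We can now state the two theorems. Recall that $R$ is the radius of $\Omega^\sharp$.

\begin{theorem}\label{plane}
Let $\alpha<0$ and let $\Omega\subset\R^2$ be a bounded, simply connected Lipschitz domain. Then
\[
\lambda(\alpha,\Omega)\le\lambda(\alpha,\Omega^\sharp)-c\,(R-r_\Omega)^2,
\]
where $c>0$ depends only on $\alpha$ and $R$. In particular \eqref{goal} holds, with equality only if $\Omega$ is a disc.
\end{theorem}

\begin{theorem}\label{space}
For every $n\ge3$ there is $\beta_n>0$ with the following property. If $\Omega\subset\R^n$ is bounded, open and convex, and $\alpha R\le-\beta_n$, then \eqref{goal} holds, with equality only if $\Omega$ is a ball.
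\end{theorem}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $|\Omega|=\pi$, and assume first that $\Omega$ is smooth and not a disc. We shall find $\psi$ such that
\begin{equation}\label{aim}
|\psi|+|\nabla\psi|\le C_0,\qquad Q(\psi)\le-c_0\min\{X,1\}^2\le-c_0(1-r_\Omega)^2,
\end{equation}
with $c_0,C_0>0$ depending only on $\beta$. The first bound will be clear from the constructions. Steps 1--3 cover all cases.

\smallskip
\emph{Step 1: either $\sigma<1$, or $k^2\le15/2$ and $X\ge3/2$.}
Here ordinary parallel coordinates suffice, as in \cite{FK} and \cite[Theorem 2.1]{DSZ}. Take $\psi=\phi(1-d)$ and write $P(\Omega)=2\pi(1+\delta)$. By \eqref{bonn}, $\delta\ge\sqrt{1+X^2/4}-1$.

By \cite{SN}, the length of $\{1-d=t\}$ is at most $2\pi(t+\delta)$ for a.e.\ $t\in(0,1)$. Write it as $2\pi(t+\delta-j(t))$. Then $0\le j\le t+\delta$, and the area constraint reads $\int_0^1j=\delta$. Since $\int_0^1te=\beta$ and $\int_0^1e=\beta+A$,
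\[
Q(\psi)=2\pi\Big(\delta A-\int_0^1e\,j\Big),\qquad\text{where}\quad e(t)\ge e(0)\big(1+\tfrac34k^2t^2\big).
\]
In particular $Q(\psi)\le2\pi\delta e(0)(\sigma-1)$, which proves \eqref{aim} when $\sigma<1$.

If $X\ge3/2$, then $\delta\ge1/4$. The number $t_1$ defined by $\int_0^{t_1}(t+\delta)\,dt=\delta$ is then at least $1/2$, and
\[
\int_0^1t^2j\ge\int_0^{t_1}t^2(t+\delta)\,dt\ge\frac{t_1^2}3\,\delta\ge\frac\delta{12}.
\]
Thus $Q(\psi)\le2\pi\delta e(0)(\sigma-1-k^2/16)$, and Lemma \ref{bessel}(ii) gives \eqref{aim}.

\smallskip
\emph{Step 2: $\sigma\ge1$ and $X\le3/2$.}
By Lemma \ref{bessel}, $k^2>5$. Hence $\beta^2+\beta>4.3$, $\beta>1.63$ and $\ell\le0.307$. Set
\[
w=\frac{1.03X}2\le0.7725,\qquad c=\frac A{2(1-w)},\qquad v=r-a,\qquad u=v+1-w,
\]
and choose
\[
\rho=A+Av+cv^2=c\,(u^2+1-w^2).
\]
On $[a,b]$ we have $\rho'-\rho=cv(2w-v)\ge0$, so $\log(\rho/A)\ge v$. Lemma \ref{bessel}(iii) then gives $D(\Xi)\le0.03\,cv^2$, and
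\[
\rho'-\rho-D(\Xi)\ge1.03\,c\,v(X-v).
\]
Moreover
\[
\tau\le\frac{2\ell u}{u^2+1-w^2}\le\tau_*:=\frac\ell{\sqrt{1-w^2}}\le0.484 .
\]
By the arithmetic-geometric mean inequality and \eqref{four}, the boundary integral in \eqref{basic} is at least
\[
8c\sqrt{1.03\cdot0.516}\int_0^X\sqrt{u\,v(X-v)}\,dv .
\]
Apply \eqref{semi} with $h=X/2\le0.75$ and $m=1-0.015X\ge0.9775$. The last integral is at least $0.923\,\pi X^2/8$. The boundary integral is therefore at least $2\pi c\cdot1.268\,w^2$.

Put $z=1-a$, so that $0\le z\le\min\{1,2w\}$. A direct computation gives
\[
2\pi\rho(0)-\int_\Omega\rho''=2\pi c\,(z^2-2wz).
\]
Since $a\le1$ and $b\le a+\frac32$, we have $\frac{b-1}{a+b}\le\frac37$. By \eqref{t0},
\[
t_0\le t_*:=\tfrac{10}7\tau_*z\le0.7\min\{1,2w\}.
\]
In particular $t_*^2\le w$. Lemma \ref{bessel}(ii) now gives
\[
E(t_0)\le c(1-w)(1+w)t_*^2=\tfrac{100}{49}\,c\,\ell^2z^2\le0.193\,cz^2 .
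\]
Adding up the terms of \eqref{basic},
\[
-\frac{Q(\psi_f)}{2\pi c}\ge1.268\,w^2-2wz+0.807\,z^2\ge\Big(1.268-\frac1{0.807}\Big)w^2\ge0.02\,w^2 .
\]
This proves \eqref{aim}.

\smallskip
\emph{Step 3: $k^2>15/2$ and $X\ge3/2$.}
Now $\beta^2+\beta>6.8$, so $\beta>2.15$ and $\ell\le0.7/(\beta+0.7)<1/4$. Set
\[
u_1=\frac2{1.03},\qquad u=(r-b+u_1)_+,\qquad c=2A(\beta+0.7)^2,\qquad\rho=A+cu^2 .
\]
On all of $[0,b]$ the function $\Xi$ is defined, and $\tau\le\ell\sqrt{c/A}\le0.7\sqrt2<1$. Hence
\[
t_0\le\xi(o)=\max_{\partial\Omega}\big(\Xi(r)-r\big)\le\Xi(0),
\]
so that $E(t_0)\le\rho(0)$. We also have $\int_\Omega\rho''\le2\pi c$, $\ \tau u\le2\ell\le\frac12$, and
\[
\rho'-\rho-D(\Xi)\ge1.03\,c\,u(u_1-u)-A .
\]
Since $u_1-\frac12<X$, the variable $u$ covers $[\frac12,u_1]$ as $r$ runs through $[a,b]$. From \eqref{basic} and \eqref{four},
\[
-Q(\psi_f)+AP(\Omega)\ge8c\sqrt{1.03}\int_{1/2}^{u_1}\sqrt{u\,(u_1-u)(u-\tfrac12)}\,du-2\pi c .
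\]
By \eqref{semi}, with $h=0.7208\ldots$ and $m=1.2208\ldots$, the right side is at least $(7.02-2\pi)c\ge0.73\,c$.

On the other hand, $Q(1)=\pi k^2-\beta P(\Omega)$ and $k^2/\beta\le\beta+1.33$. Therefore
\[
Q(\psi_f)+\frac A\beta\,Q(1)\le-A\big(1.46(\beta+0.7)^2-\pi(\beta+1.33)\big)\le-0.9A .
\]
So \eqref{aim} holds for $\psi=\psi_f$ or for $\psi=1$.

\smallskip
\emph{Step 4: Lipschitz domains.}
Let $F\colon B\to\Omega$ be conformal. Since $\partial\Omega$ is a rectifiable Jordan curve, $F'$ belongs to the Hardy space $H^1$. Thus $F'(t\,\cdot)\to F'$ in $L^1(\partial B)$ as $t\uparrow1$, and the image of every radius has finite length \cite[Chapter 3]{Du}.

Take $t_i\uparrow1$ and $\Omega_i=F(t_iB)$. Dilate $\Omega_i$ to area $\pi$, by a factor tending to $1$, apply \eqref{aim}, and scale back. We obtain functions $\psi_i$ on $\Omega_i$ which are uniformly bounded together with their gradients. A subsequence converges locally uniformly to some $\psi\in W^{1,\infty}(\Omega)$.

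The gradient bound and the finite length of the radii give $\psi_i(F(t_i\omega))\to\psi(F(\omega))$ for every $\omega\in\partial B$. Hence $\int_{\partial\Omega_i}\psi_i^2\to\bd\psi^2$. The volume terms are lower semicontinuous, and $r_{\Omega_i}\le r_\Omega$. It follows that $|\psi|\le C_0$ and $Q(\psi)\le-c_0(1-r_\Omega)^2$. This proves the theorem, since $r_\Omega=1$ only for the disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Suppose the statement fails. Then there are a sequence $\beta\to\infty$ and convex bodies $K=K_\beta$ of volume $\omega_n$, none of them a ball, on which $Q\ge0$ for all test functions. All limits below are taken along this sequence.

\smallskip
\emph{Step 1: up to translations and a subsequence, $K\to B$.}
Since $d$ is concave, $-\Delta d$ is a nonnegative measure in $K$. For smooth $W>0$, integration by parts gives
\[
Q(\exp(-\beta d)W)=\int_K\exp(-2\beta d)\big(|\nabla W|^2+\mu W^2\big)-\beta\int_K\exp(-2\beta d)W^2\,(-\Delta d).
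\]
Extend $\nu$ by $-\nabla d$, and write $\dv_TY=\dv Y-\nu\cdot DY\nu$ for a smooth vector field $Y$.

If $u$ is smooth and concave, the sum $H$ of the principal curvatures of a regular level set satisfies $0\le H|\nabla u|\le-\Delta u$. On such a level set, $\int\dv_TY=\int H\,Y\cdot\nu$. Applying this to mollifications of $d$, we get
\[
\int_K\chi(d)\dv_TY\le\int_K\chi(d)|Y|\,(-\Delta d)
\]
for continuous $\chi\ge0$ with compact support in $(0,\infty)$. By approximation this also holds for $\chi(t)=\exp(-2\beta t)$. Consequently, whenever $|Y|\le W^2$ on $K$,
\begin{equation}\label{weak}
\int_K\exp(-2\beta d)\big(|\nabla W|^2+\mu W^2-\beta\dv_TY\big)\ge0 .
\end{equation}

Suppose that $K\subset\{|x_n|\le\frac1{2C}\}$, with $C=2n$. Take
\[
Y=\exp(Cx_1)\,(1,0,\dots,0,Cx_n),\qquad W^2=\tfrac{\sqrt5}2\exp(Cx_1).
\]
Then $|Y|\le W^2$ and $\dv_TY\ge\frac34C\exp(Cx_1)\ge\frac23CW^2$. So \eqref{weak} gives $\frac23C\beta\le\mu+C^2/4$, which contradicts \eqref{asym} for large $\beta$. Thus the width of $K$ is bounded below. As the volume is fixed, the diameter is bounded. After translations, a subsequence converges to a convex body $K_\infty$ of volume $\omega_n$ containing the origin.

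Integrals over the boundary of continuous functions of $(x,\nu)$ are continuous under convergence of convex bodies. Hence, by the coarea formula, \eqref{weak} yields in the limit
\[
\int_{\partial K_\infty}\dv_TY\le N\int_{\partial K_\infty}|Y|\qquad\text{for all smooth }Y .
\]
So $\partial K_\infty$ has a generalized mean curvature vector $\vec H$ with $|\vec H|\le N$. This vector is a.e.\ normal to $\partial K_\infty$, as for every integral varifold with bounded first variation \cite[Chapter 5]{Br}. Taking $Y=x$,
\[
NP(K_\infty)=\int_{\partial K_\infty}\vec H\cdot x\le N\int_{\partial K_\infty}x\cdot\nu=Nn\omega_n .
\]
By the isoperimetric inequality, $K_\infty$ is a ball.

\smallskip
\emph{Step 2: geometric estimates near the ball.}
Put the Steiner point of $K$ at the origin. Let $\zeta=h_K-1$ and $\varepsilon=\max|\zeta|$, so that $\varepsilon\to0$. With $V_i=V_i(K)$, set
\[
q_i=\log\frac{V_i^2}{V_{i-1}V_{i+1}}\ge0,\qquad q=\sum_{i=1}^{n-1}q_i .
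\]
Then $q\to0$, and $q>0$ because $K$ is not a ball. Since $V_0=V_n=1$, we have $V_i=1+O(q)$ and $\log V_{n-1}=\frac1n\sum_iiq_i$. Therefore $\delta_1=V_{n-1}-V_n$ and $\delta_2=V_{n-1}-V_{n-2}$ satisfy
\begin{equation}\label{deltas}
\delta_1+\delta_2=q_{n-1}+O(q^2),\qquad n\delta_2=q_{n-1}-\sum_{i=1}^{n-2}iq_i+O(q^2).
\end{equation}

We claim that
\begin{equation}\label{mi}
m_i:=\frac1{n\omega_n}\int\zeta^2\,dS_i(K)\le q_1+o(q)\qquad(0\le i\le N).
\end{equation}
By approximation we may use \eqref{mixed}. The choice $f_1=f_2=\zeta$ gives
\[
\frac1{n\omega_n}\int T_i\nabla\zeta\cdot\nabla\zeta=m_i+q_{i+1}+O(q^2).
\]
The function $\zeta$ has mean $V_1-1=O(q)$ and no spherical harmonics of degree one. For $i=0$ we deduce that $\frac{2n}Nm_0\le m_0+q_1+O(q^2)$, so $m_0\le q_1+O(q^2)$. The choice $f_1=\zeta^2$, $f_2=\zeta$ gives $|m_{i+1}-m_i|=O\big(\varepsilon(m_i+q)\big)$. This proves \eqref{mi}.

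\smallskip
\emph{Step 3: the test function.}
Let $\tau=1/(n\beta)$ and $M=(1-\tau)K+\tau B$. Let $F$ be the signed distance to $\partial M$, negative in $M$. Set
\[
\Psi(t)=\phi(R_M+t)/\phi(R_M),\qquad\psi=\Psi(F),\qquad M^t=\{F<t\}.
\]
Perimeter is monotone under inclusion of convex sets, so $P(K\cap M^t)\le\min\{P(K),P(M^t)\}$. For a.e.\ $t$ this means
\[
\mathcal H^{n-1}(\partial K\setminus M^t)\ge\mathcal H^{n-1}(K\cap\partial M^t),\qquad
\mathcal H^{n-1}(\partial K\cap M^t)\le\mathcal H^{n-1}(\partial M^t\setminus K).
\]
Integrate against $(\Psi^2)'$, using the first inequality for $t>0$ and the second for $t<0$. (A similar comparison appears in \cite[Lemma 3.2]{Z}.) We obtain
\[
\int_{\partial K}\psi^2\ge P(K)+\int(1_K-1_M)\,(\Psi^2)'(F).
\]
Together with \eqref{web} for $M$, this gives
\begin{equation}\label{star}
Q(\psi)\le p(R_M)P(M)-\beta P(K)+\int(1_K-1_M)\,J(F),
\end{equation}
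where $J(t)=\Psi(t)^2\big(\mu+(p(R_M+t)-\beta)^2\big)$.

By multilinearity, $V_i(M)=V_i+i\tau(V_{i-1}-V_i)+O(\tau^2q)$. Hence $R_M=1+\delta_2+o(q)$, and \eqref{asym} gives $p(R_M)-\beta=\frac N2\delta_2+o(q)$. Also
\[
\frac{P(K)-P(M)}{n\omega_n}=N\tau\delta_2+O(\tau^2q),\qquad\frac{|K|-|M|}{n\omega_n}=-\tau\delta_1+O(\tau^2q).
\]
On $K\triangle M$ we have $|F|\le\tau\varepsilon$. By \eqref{asym}, $J(0)=N\beta+O(1)$ and $J'=(2N+o(1))\beta^2$ on $[-\tau\varepsilon,\tau\varepsilon]$. The last integral in \eqref{star} is therefore at most
\[
J(0)\big(|K|-|M|\big)+(2N+o(1))\beta^2\int_{K\triangle M}|F| .
\]

A point of $K\setminus M$ has the form $x+t\theta$, where $\theta$ is an outer normal to $M$ at $x$ and $F=t\le\tau\zeta(\theta)$. A point of $M\setminus K$ has the same form with $\theta$ normal to $K$ at $x$, and there $|F|\le-\tau\zeta(\theta)-t$. The local Steiner formula and \eqref{mi} give
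\[
\int_{K\triangle M}|F|\le\frac{\tau^2}2\int\zeta^2\,dS_N(K+2\tau B)\le\frac{\tau^2}2\,n\omega_n\big(q_1+o(q)\big).
\]
Substituting in \eqref{star} and using \eqref{deltas}, we find
\begin{align*}
\frac{Q(\psi)}{Nn\omega_n}&\le\frac{\delta_2}2-\frac{\delta_1+\delta_2}n+\frac{q_1}{n^2}+o(q)\\
&=-\frac1{2n}\Big(q_{n-1}+\sum_{i=1}^{n-2}iq_i\Big)+\frac{q_1}{n^2}+o(q)\le-\frac q{6n}+o(q).
\end{align*}
So $Q(\psi)<0$ for large $\beta$, a contradiction.
\end{proof}

\section{Further remarks and open questions}

\noindent{\bf The hypotheses.}
Simple connectivity cannot be removed from Theorem \ref{plane}, because an annulus violates \eqref{goal} as soon as $|\alpha|R>4.1115\ldots$ \cite{DSZ}. For $n\ge3$, convexity cannot be replaced by the assumption that $\Omega$ is diffeomorphic to a ball; see \cite{FNT16} and \cite[Section 4]{BFNT}.

\medskip\noindent{\bf Strong coupling.}
For a \emph{fixed} smooth domain, the behaviour of $\lambda(\alpha,\Omega)$ as $\alpha\to-\infty$ is governed by the maximal mean curvature \cite{PP}. Inequality \eqref{goal} then corresponds to a lower bound for this curvature, which in the plane is the Pestov--Ionin inequality (see \cite{Pa}). Such asymptotics give thresholds that depend on the domain. The threshold in Theorem \ref{space} does not, and no smoothness is assumed.

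\medskip\noindent{\bf Open problem.}
Prove \eqref{goal} for convex sets in dimension $n\ge3$ and for all $\alpha<0$.

\smallskip
We have not proved this. By \cite{GKP} and Theorem \ref{space}, a counterexample must have $|\alpha|R$ in a compact subinterval of $(0,\infty)$ that depends only on $n$. Our value of $\beta_n$ comes from a compactness argument and is not explicit. Moreover, \eqref{web} and the monotonicity of $p$ give \eqref{goal} for every $\alpha<0$ whenever $R_\Omega\le R$. A counterexample must therefore also have average mean curvature smaller than that of $\Omega^\sharp$.

\end{document}
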